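# The planar Brownian trace can be crossed in finitely many points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, almost surely, any two points off the trace of a planar Brownian motion can be joined by an arc that meets the trace in finitely many points. This answers a question of W. Werner. More strongly, every point of the plane is surrounded by arbitrarily small Jordan curves that meet the trace in finite sets. Consequently the trace has only finitely many disjoint arms across any annulus, it becomes totally disconnected when the boundaries of its holes are removed (a question of Burdzy), and its topological Hausdorff dimension is 1.

## 1. Introduction

Let $X=B[0,1]$ be the trace of a planar Brownian motion. We call the components of $\mathbb C\setminus X$ *holes*.

Cai and Xie [CX] showed that the probability of two disjoint arms in the trace, from distance $\varepsilon$ of the starting point to a macroscopic distance, is asymptotic to $C/\log|\log\varepsilon|$. They asked about more arms, which requires understanding tuples of points that jointly cut the trace. Indeed, by Menger's theorem the maximal number of disjoint arms is the minimal size of a cut.

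The most basic question about this number is whether it is finite. The path crosses an annulus only finitely many times, but an arm may switch strands at any double point, and the double points have dimension 2. This question underlies three known problems.

1. (Werner; see the open problems in [MP], and [BBE, Problem 5.10], [Bu2].) Can any two points of $\mathbb C\setminus X$ be joined by a curve that meets $X$ in finitely many points?
2. (Burdzy [Bu2].) Is $X$ minus the boundaries of its holes totally disconnected?
3. (Balka, Buczolich and Elekes [BBE, Problem 5.8], planar case.) What is the topological Hausdorff dimension of $X$?

**Previous results.** Burdzy [Bu1] proved that $X$ has cut points, so it is not itself a Sierpiński carpet. Lawler, Schramm and Werner [LSW] proved that the cut points have dimension $3/4$. These results and [CX] concern cuts by one point, and do not provide a finite cut in an arbitrary place. Analogues of Problem 1 were solved by Gwynne and Pfeffer [GP] for $\mathrm{SLE}_\kappa$ with $\kappa$ in a subinterval of $(4,8)$, and by Aru and Sepúlveda [AS] for two-valued sets of the Gaussian free field (GFF). To my knowledge, all three Brownian problems were open. We solve them.

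**Theorem 1.** *Let $X$ be the union of the traces, up to time 1, of finitely many independent planar Brownian motions with arbitrary starting points. Almost surely, every annulus $\{r<|w-z|<R\}$ with $0<r<R$ contains a Jordan curve that separates its two boundary circles and meets $X$ in a finite set.*

**Corollary 2.** *Almost surely, the following hold.*

*(a) For every connected open set $U$, any two points of $U\setminus X$ are joined by an arc in $U$ that meets $X$ in a finite set. In particular, the graph of holes, with two holes adjacent when their boundaries meet, is connected.*

*(b) $X$ minus the boundaries of its holes is totally disconnected.*

*(c) $X$ has a basis of open sets with finite boundaries. Its topological Hausdorff dimension is 1.*

*(d) For each $r>0$ there is a finite bound on the number of pairwise disjoint connected subsets of $X$ of diameter at least $r$. So the number of disjoint arms across any annulus is finite, and $X$ contains no homeomorphic copy of the Sierpiński carpet.*

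**Idea of the proof.** We add excursions and a critical loop soup to the path. The resulting cluster $F\supset X$ is a first passage set of a GFF.

- By lowering the level of the GFF in many small steps, we find a path whose intersection with $F$ is covered by balls with $\sum(\text{radius})^\theta$ arbitrarily small, for any given $\theta>0$. The total occupation field $T$ is moderate around each of these balls (Section 4).
- The balls can be chosen from $(F,T)$ alone. This pair does not record which loops belong to the Brownian path and which to the soup. At a positive fraction of scales, this leaves a fixed chance that the path can be cut around the ball at finitely many points. So each ball fails with conditional probability at most a power of its radius (Section 5).

A union bound then gives a finite crossing from $0$ to $\infty$ (Section 3). Exponential maps turn this into Theorem 1 (Section 6). The second step was suggested by the rewiring property of loop soups [We], though we do not use that property.

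## 2. Tools

Write $D(z,r)$ for an open disc and $\mathbb D=D(0,1)$. From now on Brownian motion has generator $\Delta$, which is harmless by scaling. Let $G_V$ be the Green function of $-\Delta$ in $V$, and let $\lambda=\sqrt{\pi/8}$.

A *soup of intensity $\alpha$* in $V$ is a Poisson process of unrooted loops with intensity $\alpha\mu_V$, where $\mu_V$ is the Brownian loop measure [LW]. This measure is conformally invariant and compatible with restriction. For bounded $V$ it gives finite mass to the loops of diameter greater than any $s>0$.

Events defined by the existence of paths or compact sets are analytic, hence universally measurable. All $\sigma$-fields are completed.

Put $\varepsilon_0=10^{-22}$. If $n$ independent events each have probability at most $\varepsilon_0$, then
$$\mathbb P(\text{at least } n/4 \text{ of them occur})\le 2^n\varepsilon_0^{n/4}\le 10^{-5n}.\tag{1}$$

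### Probabilistic facts

**(F1) Two-valued sets** ([ASW], [AS, Sections 2–3], [ALS1, Section 4]). Let $\Phi$ be a zero-boundary GFF in $\mathbb D$. By a *bounded thin local set* we mean a random connected compact set $A$, with $\partial\mathbb D\subset A\subset\overline{\mathbb D}$, and a uniformly bounded function $h_A$, harmonic off $A$, such that given $(A,h_A)$ the field $\Phi-h_A$ is a zero-boundary GFF in $\mathbb D\setminus A$.

For $a,b>0$ with $a+b\ge2\lambda$ there is a unique such set $\mathbb A_{-a,b}$ with $h_A\in\{-a,b\}$ off $A$. It is a conformally covariant function of $\Phi$, increases with $b$, and a.s. misses any given interior point. The value of $h_A$ on a complementary component is its *label*. The label at a given point has mean zero. If $a+b=2\lambda$, the components are Jordan domains whose boundaries meet $\partial\mathbb D$.

Exploring further two-valued sets, with bounded parameters, in the components gives again a bounded thin local set, and the labels add. The *first passage set* is $\mathbb A_{-a}=\overline{\bigcup_b\mathbb A_{-a,b}}$.

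**(F2) Isomorphism** ([ALS2, Propositions 5.3 and 5.5]). Let $\mathcal L$ be a soup of intensity $1/2$ in $\mathbb D$. Let $\Xi$ be an independent Poisson process of boundary-to-boundary Brownian excursions, with the intensity corresponding to the constant boundary value $2\lambda$.

Two paths of $\mathcal L\cup\Xi$ are in the same cluster if a finite chain of intersecting paths joins them. Let $F$ be the closure of the union of $\partial\mathbb D$ and all clusters that contain an excursion. Let $T$ be the occupation measure of $\Xi$ plus the centred occupation field of $\mathcal L$. (The latter is obtained by discarding short loops, subtracting the mean, and taking an $L^2$ limit.) Then there is a coupling with a GFF $\Phi$ in which
$$F=\mathbb A_{-2\lambda},\qquad T=\tfrac12:\!\Phi^2\!:+\,2\lambda\Phi+2\lambda^2 .$$

**(F3) Brownian motion as a decorated $\mathrm{SLE}_2$.** A *standard piece* is a Brownian motion $\beta$ from $0$, stopped on $\partial\mathbb D$ and rotated so that it ends at $1$. Let $\eta$ be a radial $\mathrm{SLE}_2$ from $1$ to $0$. Let $\mathcal M$ be the set of loops that meet $\eta$ in an independent soup of intensity $1$ in $\mathbb D$. One can couple $\beta$ with $(\eta,\mathcal M)$ so that:

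- the trace of $\beta$ is the union of $\eta$ and the loops of $\mathcal M$;
- the occupation measure of $\beta$ is the sum of those of the loops of $\mathcal M$.

The first statement is [SS, Theorem 1.1]. Both follow from [BS, Theorem 1.1 and Section 1.2], where $\beta$ is built by concatenating the loops. We call the loops of $\mathcal M$ *decorations*.

**(F4) Cut times.** A standard piece of duration $\tau$ a.s. has times $u<\tau$, arbitrarily close to $\tau$, with $\beta[0,u]\cap\beta[u,\tau]=\{\beta(u)\}$.

Indeed, the half-plane Brownian excursion has cut times accumulating at $0$ [V]. Until it leaves a small neighbourhood of $1$, the reversal of $\beta$ is absolutely continuous with respect to a conformal image of that excursion. Afterwards it stays at positive distance from $1$.

**(F5)** A planar Brownian trace a.s. contains no line segment [P, Theorem 1.2].

### Topological facts

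**(T1) The $n$-arc theorem** (Menger, Nöbeling; see [Wh2]). Let $X$ be a continuous image of $[0,1]$ in the plane, and let $X_1,X_2\subset X$ be disjoint closed sets. Suppose there do not exist $n$ disjoint arcs in $X$ from $X_1$ to $X_2$. Then there is a set $S$ of fewer than $n$ points such that $X\setminus S$ is a disjoint union of relatively open sets $O_1\supset X_1\setminus S$ and $O_2\supset X_2\setminus S$.

**(T2) The plane separation theorem** ([Wh1, Chapter VI, §3]). Let $A_1\subset\mathbb C$ be compact and $A_2\subset\mathbb C$ closed, with $A_1\cap A_2$ finite. Any $a_1\in A_1\setminus A_2$ and $a_2\in A_2\setminus A_1$ are separated by a Jordan curve that meets $A_1\cup A_2$ only within $A_1\cap A_2$.

**Lemma 3.** *Let $0<r<R$. Suppose $X=C\cup C'$, where $C,C'$ are compact, $C\cap C'$ is finite, $C\subset D(z,R)$ and $C'\cap\overline D(z,r)=\emptyset$. Then $\{r<|w-z|<R\}$ contains a Jordan curve that separates its boundary circles and meets $X$ in a finite set.*

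*Proof.* Apply (T2) to $C\cup\overline D(z,r)$ and $C'\cup(\mathbb C\setminus D(z,R))$, with $a_1=z$ and $a_2=z+R$. The intersection of these two sets is $C\cap C'$, which lies in the open annulus. ∎

**Lemma 4.** *Let $X$ be compact and $\Gamma$ a path. Let $O_1,\dots,O_k$ be bounded Jordan domains that cover $\Gamma\cap X$ and contain neither endpoint of $\Gamma$. If each $\partial O_i\cap X$ is finite, then the endpoints of $\Gamma$ are joined by a path in $\Gamma\cup\bigcup_i\partial O_i$ that meets $X$ in a finite set.*

*Proof.* We may assume that no $O_i$ is contained in another. Then any two of them that intersect have intersecting boundaries.

Follow $\Gamma$ until it first meets the closure of an unused domain $O_i$, necessarily on $\partial O_i$. Let $t$ be the last time at which $\Gamma\in\overline{O_i}$, so that $\Gamma(t)\in\partial O_i$. If $\Gamma(t)$ lies in none of the open domains, go along $\partial O_i$ to $\Gamma(t)$ and resume. If $\Gamma(t)\in O_l$, go along $\partial O_i$ to a point of $\partial O_l$ and repeat with $O_l$.

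Each domain is used at most once. The resulting path meets $X$ only on $\bigcup_i\partial O_i$. ∎

## 3. A finite crossing from $0$ to $\infty$

**Theorem 5.** *Let $B$ be a planar Brownian motion from $1$. Almost surely, for every $t<\infty$ there is a path from $0$ to $\infty$ that meets $B[0,t]$ in a finite set.*

Let $\mathbb P$ be the law in (F2), and fix $\varrho\in(0,1/4)$. Let $\Omega_1$ be the event that exactly one excursion meets the circle $\{|z|=\varrho\}$. It has positive probability. Put $\mathbb Q=\mathbb P(\,\cdot\mid\Omega_1)$.

Under $\mathbb Q$, the part $B$ of this excursion after its first visit to the circle is a Brownian motion stopped on $\partial\mathbb D$. Given its starting point, it is independent of $\mathcal L$ and of the rest of $\Xi$. Until the end of Section 5, $X$ denotes the trace of this path. Note that $X\subset F$.

**Sites.** Put $r_j=10^{-j}$. A *site of order $n\ge2$* is a pair $(x,n)$ with $x\in\frac12r_{2n}\mathbb Z^2$ and $|x|\le3/4$. There are at most $16\cdot10^{4n}$ sites of order $n$. The *ball* of the site is $D(x,2r_{2n})$. Its *scales* are the $n$ integers $j=n+1,\dots,2n$.

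Fix a smooth $\chi:\mathbb C\to[0,1]$, compactly supported in $\{2<|z|<8\}$ and equal to $1$ on $\{3\le|z|\le7\}$. For a given site, put
$$U_j=\{r_j<|z-x|<9r_j\},\qquad \chi_j(z)=r_j^{-2}\chi\big((z-x)/r_j\big),$$
$$W_j=T(\chi_j)+\tfrac12\int\chi_j(z)\,(G_{\mathbb D}-G_{U_j})(z,z)\,dz .$$
The annuli $U_j$ are disjoint, and $G_{\mathbb D}-G_{U_j}$ is continuous across the diagonal. We use the following terms.

- A site is *$K$-light* if $W_j\le K$ for at least $n/2$ of its scales.
- A *shield* for a site is a Jordan curve in $D(x,r_n)$ that surrounds its ball and meets $X$ in a finite set.
- A *route* is a finite family of sites whose balls cover $\Gamma\cap F$, for some path $\Gamma$ in $\overline D(0,1/2)$ from $0$ to $\{|z|=1/2\}$.
- The *$\theta$-cost* of a route is the sum of $r_{2n}^\theta$ over its sites $(x,n)$.

**Proposition A.** *For every $\varepsilon>0$ there is $K$ such that the following holds for every $\theta\in(0,1)$. With $\mathbb P$-probability at least $1-\varepsilon$, there are routes of $K$-light sites with arbitrarily small $\theta$-cost.*

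**Proposition B.** *For every $K$ there is $\theta\in(0,1)$ such that, for every site $(x,n)$ and every event $\mathcal E\in\sigma(F,T)$ on which this site is $K$-light,*
$$\mathbb Q\big(\mathcal E\cap\{(x,n)\text{ has no shield}\}\big)\le r_{2n}^\theta\,\mathbb Q(\mathcal E)+10^{-5n}.$$

It is essential that $K$ in Proposition A does not depend on $\theta$.

*Proof of Theorem 5.* Given $\varepsilon$, take $K$ from Proposition A and then $\theta$ from Proposition B. Fix $n_0\ge2$ and enumerate the finite families of sites. Let $\mathcal C$ be the first one that is a route of $K$-light sites with cost at most $r_{2n_0}^\theta$.

This route exists with $\mathbb Q$-probability at least $1-\varepsilon/\mathbb P(\Omega_1)$. It is a function of $(F,T)$, and all its sites have order at least $n_0$. Apply Proposition B with $\mathcal E=\{(x,n)\in\mathcal C\}$ and sum over sites:
$$\mathbb Q(\mathcal C\text{ exists and one of its sites has no shield})\le r_{2n_0}^\theta+16\sum_{n\ge n_0}10^{-n}.$$

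Let $X'\subset X$ be the trace of $B$ until it reaches $\{|z|=1/4\}$. Suppose that all sites of $\mathcal C$ have shields and that $\operatorname{dist}(0,X')>2r_{n_0}$. Among the interiors of the shields, keep those that meet $X'$. They cover $\Gamma\cap X'$. They have diameter at most $2r_{n_0}$, so they contain neither endpoint of $\Gamma$. Lemma 4 gives a path from $0$ to $\{|z|=1/2\}$ that meets $X'$ in a finite set. Continue it radially to $\infty$.

Letting $n_0\to\infty$ and then $\varepsilon\to0$ shows that such a path exists $\mathbb Q$-a.s. By scaling and rotation, this is the claim for a Brownian motion from $1$ stopped at radius $1/(4\varrho)$. Finally let $\varrho\to0$. ∎

## 4. Proof of Proposition A

### 4.1 Sites near a bounded thin local set are light

**Lemma 6.** *For every $H$ there is $K$ such that, for every bounded thin local set $A$ with $|h_A|\le H$ and every site $(x,n)$,*
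$$\mathbb P\big(\operatorname{dist}(x,A)\le r_{2n}/2,\ (x,n)\text{ is not }K\text{-light}\big)\le2\cdot10^{-5n}.$$

*Proof.* By the Markov property, $\Phi+2\lambda=\phi_j+\mathfrak h_j$ in $U_j$. Here the $\phi_j$ are independent zero-boundary GFFs, independent of the family of harmonic functions $(\mathfrak h_j)_j$. Expanding the Wick square in (F2) gives
$$2W_j=\ :\!\phi_j^2\!:(\chi_j)+2\phi_j(\mathfrak h_j\chi_j)+\int\mathfrak h_j^2\chi_j .\tag{2}$$
The Green function term in the definition of $W_j$ accounts for the change of Wick ordering from $\mathbb D$ to $U_j$. Put $R_j=\int\mathfrak h_j^2\chi_j\big/\int\chi_j$.

*Step 1: a Green function bound.* Condition on $(A,h_A)$ and assume $\operatorname{dist}(x,A)\le r_{2n}/2$. Let $\sigma_r$ be the uniform probability measure on $\partial D(x,r)$. We claim that, with universal constants $C,c>0$,
$$\iint G_{\mathbb D\setminus A}\,d\sigma_r\,d\sigma_{r'}\le C\min(r/r',r'/r)^c\qquad\text{for } r,r'\in[r_{2n},r_n].\tag{3}$$

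Let $t\in[r_{2n},r_n]$. A Brownian motion from $\partial D(x,t)$ has a universal probability $c_0>0$ of making a closed loop around $x$ before leaving $\{t/2<|z-x|<2t\}$. It then hits $A$, because $A$ is connected and contains $\partial\mathbb D$.

The bounded function $u(z)=\int G_{\mathbb D\setminus A}(z,w)\,\sigma_{r'}(dw)$ is the expected normalised local time on $\partial D(x,r')$ before hitting $A$. Starting from this circle, the expected local time before leaving $\{r'/2<|z-x|<2r'\}$ is a universal constant $C_0$, by scaling. Hence $\sup u\le C_0+(1-c_0)\sup u$, so $u\le C_0/c_0$.

Applying the loop estimate at successive dyadic radii shows that the probability of travelling from radius $r$ to radius $r'$ without hitting $A$ is at most $C\min(r/r',r'/r)^c$. This proves (3).

*Step 2: the harmonic parts.* Choose any points $z_j\in\operatorname{supp}\chi_j$. Then $\mathfrak h_j(z_j)$ is $\Phi+2\lambda$ tested against the harmonic measure of $U_j$ from $z_j$. This probability measure is at most $C(\sigma_{r_j}+\sigma_{9r_j})$. The decomposition in (F1) extends to such test measures by mollification.

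So, given $(A,h_A)$, the vector $(\mathfrak h_j(z_j))_j$ is Gaussian. Its means are bounded by $H+2\lambda$. By (3), its covariances lie in $[0,C10^{-c|i-j|}]$, so its covariance matrix has operator norm at most a universal $\Lambda$. With $t=1/(8\Lambda)$, diagonalisation gives
$$\mathbb E\Big[\exp\Big(t\sum_j\mathfrak h_j(z_j)^2\Big)\,\Big|\,A,h_A\Big]\le\Big(\sqrt2\,e^{2t(H+2\lambda)^2}\Big)^n.$$
Average over independent $z_j$ with densities proportional to $\chi_j$. By Jensen's inequality, the same bound holds for $\exp(t\sum_jR_j)$. Hence there is $K_1=K_1(H)$ with
$$\mathbb P\Big(\operatorname{dist}(x,A)\le r_{2n}/2,\ \sum_jR_j>K_1n\Big)\le10^{-5n}.$$
If $\sum_jR_j\le K_1n$, then at most $n/4$ scales have $R_j>4K_1$.

*Step 3: the remaining terms.* Now condition on $(\mathfrak h_j)_j$ instead of on $A$. By (2) and scaling, the $W_j$ are conditionally independent, with second moments at most $C(1+R_j^2)$. Choose $K=K(K_1)$ so that each event $\{R_j\le4K_1,\ W_j>K\}$ has conditional probability at most $\varepsilon_0$. By (1), fewer than $n/4$ of these events occur, except with probability at most $10^{-5n}$. Together with Step 2, this proves the lemma. ∎

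### 4.2 Lowering the level by a small amount

Fix $\theta\in(0,1)$, an integer $q>4/\theta$, and $\delta=2\lambda/q$. Call a complementary component of $\mathbb A_{-\delta,2\lambda-\delta}$ *low* if its label is $-\delta$.

**Lemma 7.** *Fix distinct $a,b\in\partial\mathbb D$. Almost surely, one of the two closed boundary arcs from $a$ to $b$ contains a compact set $E\ni a,b$ with the following properties. Its Hausdorff dimension is less than $\theta/2$. The two endpoints of each gap of $E$ in this arc lie on the boundary of a single low component.*

*Proof.* We use the construction of $\mathbb A_{-\delta,2\lambda-\delta}$ in [AS, Section 3.2.1], which may be started from any two boundary points.

It begins with the level line from $a$ to $b$ with value $-\delta$ on its left and $2\lambda-\delta$ on its right. This is a continuous simple curve with the law of $\mathrm{SLE}_4(\rho;-2-\rho)$, where the left weight is $\rho=-\delta/\lambda=-2/q$ [WaW]. Let $E$ be its intersection with the closed left boundary arc.

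Each gap of $E$, together with the part of the level line joining its endpoints, bounds a domain. The boundary values are $0$ on the gap and $-\delta$ on the level line. In this domain the construction draws a second level line between the two endpoints, with its $-\delta$ side facing the first line. The weight on that side is $0$, so the two lines meet only at their endpoints. They therefore enclose one low component, whose boundary contains both endpoints of the gap.

For $\rho\in(-2,0)$, an $\mathrm{SLE}_4(\rho)$ with one force point meets the boundary in a set of dimension $1-(\rho+2)^2/4$ ([MW, Theorem 1.6]; see also [WeW]). This upper bound also holds for $E$. Indeed, the positive times at which the curve hits the left boundary are covered by countably many bounded intervals, each starting at a rational time, on which the driving function stays a fixed distance from the right force point. On such an interval that force point contributes a bounded drift, which Girsanov's theorem removes. The Loewner map at the start of the interval is analytic along the remaining boundary, so it preserves dimension.

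Thus $\dim E\le1-(1-1/q)^2\le2/q<\theta/2$. ∎

Given a family of *free* domains, we define the *price* of a finite sequence $z_0,\dots,z_k$ as follows. The step from $z_i$ to $z_{i+1}$ costs nothing if both points lie on the boundary of one free domain. Otherwise it costs $|z_i-z_{i+1}|^\theta$.

**Lemma 8.** *Let $V\subset\mathbb D$ be a Jordan domain. Sample $\mathbb A_{-\delta,2\lambda-\delta}$ in $V$ and declare its low components free. Almost surely, any two points of $\partial V$ are joined by sequences in $\partial V$ of arbitrarily small price.*

No regularity of $\partial V$ is assumed. This is what allows us to iterate the lemma without loss.

*Proof.* Let $f(z)=\sum_kc_kz^k$ map $\mathbb D$ conformally onto $V$, and extend it to a homeomorphism of the closures. Since $V$ has area at most $\pi$, we have $\sum k|c_k|^2\le1$. Let $d\zeta$ be the uniform probability measure on $\partial\mathbb D$. For $a,b\in\partial\mathbb D$ we have $|a^k-b^k|^2\le2k|a-b|$, so
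$$\int|f(\zeta a)-f(\zeta b)|^2d\zeta=\sum_k|c_k|^2|a^k-b^k|^2\le2|a-b|.\tag{4}$$

Write the labelled set in $V$ as $f(\mathbb A)$, where $\mathbb A$ is the labelled set in $\mathbb D$. Let $d_{\mathbb A}(a,b)$ be the infimum of the prices of sequences in $\partial V$ from $f(a)$ to $f(b)$. This is a pseudometric bounded by $|f(a)-f(b)|^\theta$, so it is continuous. It therefore suffices to show that $d_{\mathbb A}(a,b)=0$ a.s. for fixed $a\ne b$.

Take $E$ from Lemma 7, and let $\varepsilon>0$. Since $E$ is compact with zero $\theta/2$-dimensional Hausdorff measure, there are points
$$a=a_1\le b_1<a_2\le b_2<\dots<a_k\le b_k=b$$
of $E$, ordered along the arc, such that each $(b_i,a_{i+1})$ is a gap and $\sum_i|a_i-b_i|^{\theta/2}<\varepsilon$. To find them, take a finite cover by arcs, merge overlapping arcs, and shrink each arc until its endpoints lie in $E$.

For the rotated set $\zeta\mathbb A$, the steps across the rotated gaps are free. By (4) and Jensen's inequality,
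$$\int d_{\zeta\mathbb A}(\zeta a,\zeta b)\,d\zeta\le\sum_i\int|f(\zeta a_i)-f(\zeta b_i)|^\theta d\zeta\le2\varepsilon .$$
So the left side vanishes a.s. Now $\zeta\mathbb A$ has the same law as $\mathbb A$. By Fubini's theorem, for almost every $\zeta$ we have $d_{\mathbb A}(\zeta a,\zeta b)=0$ a.s. Let $\zeta\to1$ along a sequence of such values. ∎

### 4.3 Iteration

Given $\varepsilon$, choose $H>2\lambda$ with $2\lambda/H<\varepsilon$, and take $K$ from Lemma 6. Neither constant depends on $\theta$. Now fix $\theta$, and take $\delta$ as in Section 4.2.

We define a tree of Jordan domains, called *cells*. The root $\mathbb D$ has generation $0$ and *height* $2\lambda$. In each cell of height $v\in(0,H)$, explore $\mathbb A_{-\delta,2\lambda-\delta}$ for the conditional zero-boundary GFF in that cell. The complementary components are its children, and have heights $v-\delta$ or $v+2\lambda-\delta$. Other cells have no children. All heights are multiples of $\delta$ in $[0,H+2\lambda)$.

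Let $A_N$ be the bounded thin local set obtained after $N$ generations. On each of its complementary components, $h_{A_N}$ is the height minus $2\lambda$. So $|h_{A_N}|\le H$. We record four facts.

**(i) Cells of height $0$ do not meet $F$.** Fix $N$ and $b>H+2\lambda$. In each component of $\mathbb D\setminus A_N$ of height $v>0$, explore $\mathbb A_{-v,b-v}$. By uniqueness in (F1), the result is $\mathbb A_{-2\lambda,b-2\lambda}$. It misses all height-$0$ cells of generation at most $N$. These cells are open, so they also miss the closure of the union over $b$, which is $F$.

**(ii) Boundaries of cells can be travelled at no cost.** Declare the height-$0$ cells free. Let $d_N$ be the pseudometric on $A_N$ given by the infimum of the prices of sequences in $A_N$. Almost surely, if $V$ is a cell of generation $g$ and height $k\delta<H$, and $N\ge g+k$, then $d_N$ vanishes on $\partial V\times\partial V$.

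We prove this by induction on $k$. The case $k=0$ holds by definition. For $k\ge1$, apply Lemma 8 conditionally in $V$; there are only countably many cells. The low children of $V$ have generation $g+1$ and height $(k-1)\delta$. By the induction hypothesis, each step that is free in Lemma 8 has $d_N$-length zero. The triangle inequality finishes the induction.

**(iii) With probability at least $1-\varepsilon$, the origin lies in a cell of height $0$.** The heights of the successive cells containing $0$ form a mean-zero random walk from $2\lambda$, stopped on leaving $(0,H)$. It ends at $0$ or at a value at least $H$. By optional stopping, the latter has probability at most $2\lambda/H$.

**(iv) Sites near $A_N$ are light.** Almost surely, for every $N$, all but finitely many sites with $\operatorname{dist}(x,A_N)\le r_{2n}/2$ are $K$-light. This follows from Lemma 6 and the Borel–Cantelli lemma.

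Work on the event in (iii). Let $\mathbb D=V_0\supset\dots\supset V_g$ be the cells containing $0$, and put $N=g+\lceil H/\delta\rceil$. By (F1), $\partial V_{i+1}$ meets $\partial V_i$. So by (ii) there are sequences $z_0,\dots,z_k$ in $A_N$, from $\partial V_g$ to $\partial\mathbb D$, of arbitrarily small price.

Turn such a sequence into a path. Go from $0$ to $z_0$ inside $V_g$. Make each free step through the interior of its height-$0$ cell, and each other step along a straight segment. Stop on reaching $\{|z|=1/2\}$. By (i), this path meets $F$ only in the segments and at the points $z_i$.

Consider a segment $[z_i,z_{i+1}]$ of length $\ell>0$ that meets $\overline D(0,1/2)$. Choose $n$ with $r_{2n+2}<\ell\le r_{2n}$, and a grid point $x$ within $r_{2n}/2$ of $z_i$. If the price is small enough, then $n$ is large, so $(x,n)$ is a site and is $K$-light by (iv). Its ball covers the segment, and $r_{2n}^\theta\le100\,\ell^\theta$.

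Similarly, each of the finitely many points $z_i\in\overline D(0,1/2)$ is covered by the ball of a $K$-light site of arbitrarily high order. We obtain routes of $K$-light sites with arbitrarily small cost. This proves Proposition A. ∎

## 5. Proof of Proposition B

The GFF plays no role in this section.

### 5.1 Brownian pieces without their large loops

Let $(\beta,\eta,\mathcal M)$ be as in (F3). Parametrise $\eta$ by $[0,1]$, from $1$ to $0$, using a deterministic increasing function of capacity. Let $Y^s$ be the union of $\eta$ and the decorations of diameter at most $s$. These sets are compact and decrease to $\eta$ as $s\downarrow0$.

Call $t\in(0,1)$ a *break time* if, for some $s>0$, we can write $Y^s=Y^-\cup Y^+$ with $Y^\pm$ compact and
$$Y^-\supset\eta[0,t],\qquad Y^+\supset\eta[t,1],\qquad Y^-\cap Y^+=\{\eta(t)\}.$$
The same then holds for all smaller $s$.

**Lemma 9.** *Almost surely, the break times are dense in $[0,1]$.*

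*Proof.* Fix a rational $t_0\in(0,1)$. Let $f:\mathbb D\to\mathbb D\setminus\eta[0,t_0]$ be the conformal map with $f(0)=0$ and $f(1)=\eta(t_0)$. It extends continuously to $\overline{\mathbb D}$.

Pull back by $f$ the arc $\eta[t_0,1]$ and the decorations that miss $\eta[0,t_0]$. By the Markov property of SLE, and the restriction and conformal invariance of the soup, we get a copy of $(\eta,\mathcal M)$. Its union is the trace of a standard piece $\beta'$, of duration $\tau$.

For a cut time $u$ as in (F4), put $C^+=f(\beta'[0,u])$ and $C^-=f(\beta'[u,\tau])$. These compact sets meet in one point, and $C^+$ is disjoint from $\eta[0,t_0]$. The arc $\eta[t_0,1]$ runs from $C^-$ to $C^+$ inside their union. So the common point is $\eta(t)$ for some $t>t_0$, with $\eta[t_0,t]\subset C^-$ and $\eta[t,1]\subset C^+$.

Take $s<\operatorname{dist}(C^+,\eta[0,t_0])$, and let $N_s$ be the closed $s$-neighbourhood of $\eta[0,t_0]$. Then $Y^s\subset C^+\cup C^-\cup N_s$. The sets
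$$Y^+=Y^s\cap C^+,\qquad Y^-=Y^s\cap(C^-\cup N_s)$$
show that $t$ is a break time. Finally, $t\to t_0$ as $u\to\tau$. ∎

Put $\mathsf{In}=\{|z|\le4\}$ and $\mathsf{Out}=\{|z|\ge6\}$. A *placement* of $k$ pieces is a tuple of maps $\pi_i(z)=x_i+\zeta_iz$, with $4\le|x_i|\le6$ and $|\zeta_i|=1$. The placements form a compact space.

Take $k$ independent copies $(\eta_i,\mathcal M_i)$. We say that they are *$s$-split* for a given placement if we can write $Y_i^s=C_i\cup C_i'$, with $C_i,C_i'$ compact and $C_i\cap C_i'$ finite, in such a way that
$$\pi_iC_i\cap\mathsf{Out}=\emptyset,\qquad \pi_iC_i'\cap\mathsf{In}=\emptyset,\qquad \pi_iC_i\cap\pi_lC_l'=\emptyset\quad(i\ne l).\tag{5}$$
This property persists when $s$ decreases. For $k=0$ it holds trivially.

**Lemma 10.** *For each $k$, the probability of being $s$-split tends to $1$ as $s\downarrow0$, uniformly over placements.*

*Proof.* First fix a placement. We show that a.s. the pieces are $s$-split for some $s>0$.

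*The arcs.* A standard piece a.s. misses any given point other than $0$ and $1$. Apply this to a countable dense subset of an independent arc. It follows that for $i\ne l$ the compact set $\pi_i\eta_i\cap\pi_l\eta_l$ contains no arc. Being a subset of an arc, it is totally disconnected.

A finite union of totally disconnected compact sets is totally disconnected. So $Z=\bigcup_{i\ne l}(\pi_i\eta_i\cap\pi_l\eta_l)$ is a disjoint union of compact sets $Z_1,Z_2$ with $Z_1\cap\mathsf{Out}=Z_2\cap\mathsf{In}=\emptyset$. The sets $\mathsf{In}\cup Z_1$ and $\mathsf{Out}\cup Z_2$ are at some distance $d>0$.

By Lemma 9, we can cut each $\pi_i\eta_i$ at finitely many break times into closed subarcs of diameter less than $d$. Call a subarc *inner* if it misses $\mathsf{Out}\cup Z_2$, and *outer* otherwise. Outer subarcs miss $\mathsf{In}\cup Z_1$. An inner and an outer subarc of different arcs are disjoint, since a common point would lie in $Z_1\cup Z_2$.

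*The decorations.* Consider one arc $\eta$, with chosen break times $t_1<\dots<t_p$. Put $t_0=0$ and $t_{p+1}=1$. For a common $s_0$, let $Y^{s_0}=Y_l^-\cup Y_l^+$ be the decomposition at $t_l$, and put $Y_{p+1}^-=Y^{s_0}$. For $s\le s_0$, define the blocks
$$P_l^s=Y^s\cap Y_1^+\cap\dots\cap Y_l^+\cap Y_{l+1}^-,\qquad 0\le l\le p.$$
They are compact, they cover $Y^s$, and any two share at most one point. As $s\downarrow0$, the block $P_l^s$ decreases to $\eta[t_l,t_{l+1}]$.

For the $i$-th piece, let $C_i$ be the union of the blocks of inner subarcs, and $C_i'$ the union of the blocks of outer subarcs. Then $C_i\cap C_i'$ is finite. The conditions (5) hold for the limits of these sets as $s\downarrow0$. By compactness, they hold for all small $s$.

*Uniformity.* For a fixed outcome and a fixed $s$, the conditions (5) are open in the placement. By Fatou's lemma, the probability of being $s$-split is a lower semicontinuous function of the placement. These functions increase pointwise to $1$ on a compact space, so they converge uniformly. ∎

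### 5.2 Good scales

Fix $K$ and a site $(x,n)$, and work under $\mathbb Q$. Put $M_j=\{4r_j\le|z-x|\le6r_j\}$.

We cut *pieces* out of $B$ by successive stopping times. Wait until $B$ is in one of the sets $M_j$, $n<j\le2n$. Then run it until it has moved distance $r_j$; this is a piece of scale $j$. Repeat, allowing waiting times of length zero.

There are finitely many pieces, by uniform continuity. Let $m_j$ be the number of pieces of scale $j$. They lie in $\{3r_j\le|z-x|\le7r_j\}$, and they cover the part of $X$ in the interior of $M_j$.

The *skeleton* $\mathcal S$ consists of the endpoints of the pieces, the portions of $B$ outside the pieces (each with its clock started at zero), and the rest of $\Xi$. By the strong Markov property and rotation invariance, given $\mathcal S$ the pieces are images of independent standard pieces under similarities determined by $\mathcal S$. They are also independent of $\mathcal L$.

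Enlarge the probability space so that each piece carries its own arc and decorations as in (F3), independently. After centring at $x$ and rescaling by $r_j^{-1}$, the similarities of scale $j$ form a placement. So it makes sense to ask whether the pieces of scale $j$ are $s$-split.

Let $\xi_j$ be the centred occupation field of the loops of $\mathcal L$ contained in $U_j$, tested against $\chi_j$. The $\xi_j$ are independent, and by scaling they have a common law that does not depend on the site. The other loops of $\mathcal L$ have expected occupation density $\frac12(G_{\mathbb D}-G_{U_j})(z,z)$ in $U_j$. Therefore $W_j-\xi_j$ is the uncentred occupation measure of those other loops and of $\Xi$, tested against $\chi_j$. In particular,
$$W_j\ge\xi_j+\tau_{j,1}+\dots+\tau_{j,m_j},\tag{6}$$
where the $\tau_{j,i}>0$ are the durations of the standard pieces of scale $j$.

We now choose three constants, in this order. They depend only on $K$.

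1. Choose $m\ge1$ so that $\xi+\tau_1+\dots+\tau_m\le K$ has probability at most $\varepsilon_0$, for independent copies of these variables.
2. By Lemma 10, choose $s$ so that any $k\le m$ pieces, in any placement, are $s$-split with probability at least $1-\varepsilon_0/2$.
3. Choose $L\ge1$ so that a Poisson variable of mean $(m+\frac12)\,\mu_{\{1<|z|<9\}}(\operatorname{diam}>s)$ exceeds $L$ with probability at most $\varepsilon_0/2$.

A *big loop of scale $j$* is a loop of diameter greater than $sr_j$ that either belongs to $\mathcal L$ and is contained in $U_j$, or decorates a piece of scale $j$. Its *owner* is $\mathcal L$ or that piece, respectively.

Call scale $j$ *good* if $m_j\le m$, its pieces are $s$-split, and it has at most $L$ big loops. Call it *exceptional* in either of the following cases:

- $m_j\le m$ and the scale is not good;
- $m_j>m$ and $\xi_j+\tau_{j,1}+\dots+\tau_{j,m}\le K$.

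Given $\mathcal S$, different scales are exceptional independently, each with probability at most $\varepsilon_0$. By (6), a scale with $W_j\le K$ is good or exceptional. Let $n_{\rm good}$ be the number of good scales. Then (1) gives
$$\mathbb Q\big((x,n)\text{ is }K\text{-light},\ n_{\rm good}<n/4\big)\le10^{-5n}.\tag{7}$$

### 5.3 Forgetting the owners

Let $\mathcal H$ be the $\sigma$-field generated by:

- the skeleton and the $\mathrm{SLE}_2$ arcs of all pieces;
- all loops of $\mathcal L$ and all decorations that are not big, with their owners;
- for each $j$, the set of big loops of scale $j$, *without* their owners.

The set of good scales is $\mathcal H$-measurable.

**Lemma 11.** *$T$ and $F$ are $\mathcal H$-measurable.*

*Proof.* By (F3), each big loop contributes its occupation measure to $T$ exactly once, whoever owns it. There are finitely many big loops, and the centring in $T$ is deterministic. All other contributions to $T$ are recorded in $\mathcal H$. So $T$ is $\mathcal H$-measurable.

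Let $Y$ be the union of the paths in the skeleton, the $\mathrm{SLE}_2$ arcs, and the decorations that are not big. Let $\mathcal L'$ consist of $\mathcal L$ together with the big decorations. Both $Y$ and $\mathcal L'$ are $\mathcal H$-measurable.

The union of the excursions is the union of $Y$ and the big decorations, and every big decoration meets $Y$. So the union of the clusters that contain an excursion consists of $Y$ and all loops of $\mathcal L'$ joined to $Y$ by a finite chain of intersecting loops of $\mathcal L'$. This determines $F$. ∎

Given the skeleton and the arcs, the big loops of scale $j$ are a superposition of $m_j+1$ independent Poisson processes. The one owned by $\mathcal L$ has intensity $\frac12\mu_{U_j}$, restricted to diameters greater than $sr_j$. Each of the others has as intensity a restriction of $\mu_{U_j}$ to a subset of these loops. These processes are independent across scales, and independent of the loops that are not big.

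Hence, given $\mathcal H$, the owners of the big loops are independent. Each big loop of scale $j$ is owned by $\mathcal L$ with probability at least $1/(1+2m_j)$.

Let $\mathcal O_j$ be the event that $\mathcal L$ owns every big loop of scale $j$. Given $\mathcal H$, these events are independent. At a good scale, $\mathcal O_j$ has conditional probability at least
$$p=(1+2m)^{-L}.$$

Suppose that $j$ is good and $\mathcal O_j$ occurs. In rescaled coordinates, the pieces of scale $j$ then have traces exactly $\pi_iY_i^s$. So $X=C\cup C'$, where
$$C=(X\cap\mathsf{In})\cup\bigcup_i\pi_iC_i,\qquad C'=(X\cap\mathsf{Out})\cup\bigcup_i\pi_iC_i' .$$
By (5), these sets satisfy the hypotheses of Lemma 3 with radii $4$ and $6$. That lemma provides a shield. Therefore
$$\mathbb Q(\text{no shield}\mid\mathcal H)\le(1-p)^{n_{\rm good}}.$$

Let $\mathcal E$ be as in Proposition B. By Lemma 11, $\mathcal E\in\mathcal H$. Using (7), we get
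$$\mathbb Q(\mathcal E\cap\{\text{no shield}\})\le(1-p)^{n/4}\,\mathbb Q(\mathcal E)+10^{-5n}.$$
Choose $\theta\in(0,1)$ with $(1-p)^{1/4}\le10^{-2\theta}$. This proves Proposition B, and completes the proof of Theorem 5. ∎

## 6. Proof of Theorem 1 and Corollary 2

We need one more elementary fact.

**Lemma 12.** *If an arc $\gamma$ contains points $a,b,c$, then $\gamma-\gamma=\{z-w:z,w\in\gamma\}$ has area at least $|\det(b-a,c-a)|$.*

*Proof.* We may assume the determinant is nonzero. Let $\Lambda$ be the lattice generated by $b-a$ and $c-a$. Let $\alpha_1,\alpha_2:[0,1]\to\gamma$ be paths from $a$ to $b$ and from $a$ to $c$.

The map $(s,t)\mapsto\alpha_1(s)-\alpha_2(t)$ induces a continuous map $\mathbb R^2/\mathbb Z^2\to\mathbb C/\Lambda$. By linear interpolation, it is homotopic to the homeomorphism $(s,t)\mapsto s(b-a)-t(c-a)$. So it has degree $\pm1$ and is onto. Thus $\gamma-\gamma$ projects onto $\mathbb C/\Lambda$, whose area is $|\det(b-a,c-a)|$. ∎

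*Proof of Theorem 1.* First let $X=B[0,1]$ for a single Brownian motion from $0$.

*Step 1: arcs with a prescribed displacement.* For $v\ne0$, let $N(v)$ be the supremum of the sizes of families of disjoint arcs in $X$, each having endpoints that differ by $v$.

Fix $v$ and put $e_v(z)=\exp(2\pi iz/v)$. By conformal invariance, $e_v(X)$ is the trace, up to a finite time, of a Brownian motion from $1$. By Theorem 5, there is a.s. a path $\Gamma$ from $0$ to $\infty$ that meets $e_v(X)$ in a finite set. Since $X$ is bounded, $X\cap e_v^{-1}(\Gamma)$ is also finite.

An arc with endpoints $z$ and $z+v$ is mapped by $e_v$ to a closed curve that winds once around $0$. This curve must meet $\Gamma$. Hence
$$N(v)\le\#\big(X\cap e_v^{-1}(\Gamma)\big)<\infty.$$
By Fubini's theorem, a.s. $N(v)<\infty$ for Lebesgue-almost every $v$.

*Step 2: arbitrary arcs.* Fix an outcome for which Step 1 and (F5) hold, and let $r>0$. There is $c>0$ such that every arc in $X$ of diameter at least $r$ contains three points spanning a parallelogram of area at least $c$. Otherwise a Hausdorff limit of such arcs would be a connected subset of $X$ of diameter at least $r$ contained in a line, contradicting (F5).

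Suppose $\gamma_1,\dots,\gamma_k\subset X$ are disjoint arcs of diameter at least $r$. A given $v\ne0$ belongs to at most $\min(N(v),k)$ of the sets $\gamma_i-\gamma_i$. By Lemma 12,
$$c\le\frac1k\sum_{i=1}^k\operatorname{area}(\gamma_i-\gamma_i)\le\int_{|v|\le\operatorname{diam}X}\min\big(N(v)/k,\,1\big)\,dv .$$
The right side tends to $0$ as $k\to\infty$, by dominated convergence. So $k$ is bounded.

*Step 3: Jordan curves.* Given an annulus $\{r<|w-z|<R\}$, choose $r<r'<R'<R$. Put $X_1=X\cap\overline D(z,r')$ and $X_2=X\setminus D(z,R')$. By Step 2, the number of disjoint arcs in $X$ from $X_1$ to $X_2$ is bounded. Take $S,O_1,O_2$ from (T1), and put
$$C=(O_1\cup S)\cap\overline D(z,R'),\qquad C'=(O_2\cup S)\setminus D(z,r').$$
These compact sets cover $X$ and intersect only within the finite set $S$. Lemma 3 gives the required curve. Steps 2 and 3 are deterministic, so the conclusion holds for all annuli simultaneously.

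*Step 4: several Brownian motions.* The property passes to subsets of $X$, and by scaling it holds for $B[0,2k]$. Let $B^1,\dots,B^k$ be independent Brownian motions, and let $t>0$. The joint law of their restrictions to $[t,1+t]$ is absolutely continuous with respect to the joint law of the restrictions of $B$ to the intervals $[2i-1,2i]$, $1\le i\le k$. So a.s. the property holds for $\bigcup_iB^i[t,1]$, for every rational $t\in(0,1)$.

Given an annulus, choose a concentric closed subannulus that avoids all the starting points. For small $t$ it avoids $\bigcup_iB^i[0,t]$. Apply the property to its interior. ∎

*Proof of Corollary 2.* By Theorem 1, every point lies in arbitrarily small Jordan domains whose boundaries meet $X$ in finite sets.

(a) Join the two points by a path $\Gamma$ in $U$. Cover the compact set $\Gamma\cap X$ by finitely many such domains, whose closures lie in $U$ and avoid the two points. Lemma 4 gives a path meeting $X$ in a finite set, and this path contains an arc with the same endpoints. The arc visits a finite sequence of holes, in which consecutive holes share a boundary point.

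(b) A connected subset of $X$ with two distinct points must meet a Jordan curve $J$ that separates them, and we may choose $J$ with $J\cap X$ finite. Each point of $J\cap X$ is an endpoint of an open arc of $J\setminus X$. So it lies on the boundary of a hole.

(c) The intersections of these domains with $X$ form the required basis. By definition [BBE], the topological Hausdorff dimension is the infimum of those $d$ for which $X$ has a basis whose boundaries have Hausdorff dimension at most $d-1$, the empty set having dimension $-1$. So it is at most $1$. It is at least $1$ because $X$ contains an arc.

(d) Cover $X$ by finitely many such domains of diameter less than $r$. Their boundaries meet $X$ in a finite set, and every connected subset of $X$ of diameter at least $r$ contains a point of this set. Finally, a homeomorphic copy of the Sierpiński carpet contains infinitely many disjoint arcs with diameters bounded below. ∎
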